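\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\tf}{\textsc{f}}
\newcommand{\g}{\gamma}
\newcommand{\gd}{\delta}

\title[Weak pinning of self--avoiding walks]{Localization by arbitrarily weak pinning\\ for self--avoiding walks in dimension $d\ge2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the self--avoiding walk on $\Z^d$, $d\ge 2$, rewarded for its visits to a hyperplane that it is free to cross. We prove that every positive reward localizes the walk, as conjectured by Hammersley, Torrie and Whittington in 1982. The proof uses Renewal Theory. Its main step is a quantitative form of sub--ballisticity, valid in every dimension: for some $\eta>0$, a uniformly chosen self--avoiding walk of length $N$ has diameter less than $N/(\log N)^\eta$ with probability at least $1-\exp(-N^{2/3})$, for all large $N$.
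\end{abstract}

\maketitle

\section{Introduction}

\subsection{Definition of the model}

Fix $d\ge2$. We write $e_1,\dots,e_d$ for the canonical basis of $\Z^d$ and $y^{(j)}$ for the $j$--th coordinate of $y\in\Z^d$. By a {\sl walk} of length $N$ we always mean a nearest neighbor path $\g=(\g_0,\dots,\g_N)$ with $\g_0=0$ and with distinct vertices. The number $c_N$ of these walks satisfies
\begin{equation}\label{eq:HW}
\mu^N\,\le\, c_N\,\le\,\mu^N e^{C\sqrt N},
\end{equation}
where $\mu\ge2$ is the {\sl connective constant}, cf. \cite{HW} and \cite[\S3.1]{MS}. Throughout the paper $c$ and $C$ are positive constants that depend only on $d$ and may change from line to line.

Given a finitely supported {\sl potential} $V:\Z\to\R$, the model is the probability measure on walks of length $N$ defined by
\[
\bP_{V,N}(\g)\,:=\,\frac1{Z_{V,N}}\,\exp\bigg(\sum_{i=1}^N V\big(\g_i^{(d)}\big)\bigg),
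\]
and its {\sl free energy} is
\[
\tf(V)\,:=\,\liminf_{N\to\infty}\frac1N\log Z_{V,N}\,-\,\log\mu\,.
\]
The case of main interest is $V=\beta\ind_{\{0\}}$, in which each visit to the hyperplane $\{y^{(d)}=0\}$ earns a reward $\beta$. We then write $\tf(\beta)$. This is a true limit, it is convex in $\beta$, and it vanishes for $\beta\le0$, cf. \cite{HTW,Mad}. The walk is {\sl localized}, or adsorbed, when $\tf(\beta)>0$. In that case a positive fraction of its vertices lies in the hyperplane. The critical point is
\[
\beta_c\,:=\,\sup\{\beta:\ \tf(\beta)=0\}\,\ge\,0\,.
\]

\subsection{The directed case}

For {\sl directed} paths the corresponding questions have complete answers. The contacts cut a directed path into independent excursions, so the partition function solves a renewal equation, and the transition takes place when the kernel of this equation has total mass one. Caravenna, Giacomin and Zambotti \cite{CGZ} used this structure for paths above a hard wall ({\sl wetting models}) and obtained the precise behavior in every regime. The wall makes the kernel defective, and a threshold reward is needed to localize the path. If the wall is removed, recurrence of the one--dimensional walk gives $\beta_c=0$ at once, cf. \cite{Gia}.

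As models of polymers, directed paths are solvable substitutes for the self--avoiding walk, and one would like to know which of their predictions survive. The argument above does not, because the excursions of a self--avoiding walk interact with each other.

\subsection{The phase diagram and the size of the walk}

The rigorous study of the undirected model was started by Hammersley, Torrie and Whittington \cite{HTW}. The results closest to ours are the following.
\begin{itemize}
\item[(i)] With a hard wall the critical reward is strictly positive \cite{HTW}. On the hexagonal lattice it is known exactly \cite{BBDDG}.
\item[(ii)] Without the wall it was conjectured in \cite{HTW} that $\beta_c=0$. Madras \cite{Mad} reduced this conjecture to showing that the polymers of size $N$ whose span is less than $N/(\log N)^2$ are not too rare.
\item[(iii)] Duminil--Copin and Hammond \cite{DCH} proved that the walk is sub--ballistic on $\Z^d$, $d\ge2$: its diameter is $o(N)$. Their theorem gives no rate. For $d\ge5$ the walk is diffusive \cite{HS}. On the hexagonal lattice Krachun and Panagiotis \cite{KP} obtained the bound $O(N/\log N)$, using the parafermionic observable, which is not available on $\Z^d$.
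\end{itemize}
We know of no earlier proof of the conjecture, and of no earlier rate in (iii), on $\Z^2$, $\Z^3$ or $\Z^4$.

\subsection{Outline of the results}

Our main result, Theorem~\ref{th:main}, proves the conjecture. In every dimension $d\ge2$
\[
\sum_{y\in\Z}V(y)>0\quad\Longrightarrow\quad\tf(V)>0\,,
\qquad\text{and in particular}\qquad \beta_c=0\,.
\]
On the way we prove, in Theorem~\ref{th:sub}, that for some $\eta=\eta(d)>0$ and all large $N$
\begin{equation}\label{eq:intro}
\bP_{0,N}\bigg(\max_{i,j}|\g_i-\g_j|_\infty\,\ge\,\frac N{(\log N)^\eta}\bigg)\,\le\,\exp\big(-N^{2/3}\big).
\end{equation}

Our exponent $\eta$ is very small, so \eqref{eq:intro} does not meet the criterion of \cite{Mad}, and a second argument is required. A walk contained in a slab of thickness $W$ spends a fraction of order $1/W$ of its time in some layer. It is therefore enough to confine the walk at an entropic cost $o(1/W)$ per step. Gluing parts of diameter $W$ at a price polynomial in $W$ would cost $\log W$ per part, which is more than \eqref{eq:intro} can pay. We use instead Kesten's renewal structure, in a direction {\sl parallel} to the hyperplane. At suitable scales this lowers the cost to $O(\log\log W)$ per part, and then any $\eta>0$ suffices.

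The only facts on self--avoiding walks that we use without proof are the classical bounds \eqref{eq:HW} and \eqref{eq:HW2}. The paper is divided as follows.
\begin{itemize}
\item[--] Section~\ref{sec:ren} describes the renewal structure of bridges and the {\sl zigzags} that obstruct it.
\item[--] Section~\ref{sec:mass} contains the proof of \eqref{eq:intro}.
\item[--] Section~\ref{sec:loc} bounds the cost of confinement and deduces localization.
\item[--] Appendix~\ref{app:cone} contains a random walk estimate needed in Section~\ref{sec:mass}.
\end{itemize}

\section{Bridges and Renewal Theory}\label{sec:ren}

For a walk $\g$ we denote by $N=N(\g)$ its length and by $D=D(\g):=\max_{i,j}|\g_i-\g_j|_\infty$ its diameter. We call $x_i:=\g_i^{(1)}$ the {\sl level} at time $i$. The {\sl weight} of $\g$ is $w(\g):=\mu^{-N}$, and the weight of a set of walks is the sum of the weights of its elements. A part of a walk is identified with its translate starting at $0$.

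\subsection{The critical renewal process}

A walk is a {\sl bridge} if $0<x_i\le x_N$ for $1\le i\le N$. Its {\sl width} is $X:=x_N$, so that $X\le D\le N$. The walk of length zero counts as a bridge. A time $j$ is a {\sl renewal time} of a bridge if $x_i\le x_j$ for $i\le j$ and $x_i>x_j$ for $i>j$. A bridge with $N\ge1$ is {\sl irreducible} if its only renewal times are $0$ and $N$. Concatenation is a bijection between finite sequences of irreducible bridges and bridges. We call the terms of the sequence the {\sl pieces} of the bridge.

For $t\ge0$ and $f\in\R$ we set $w_{t,f}(\g):=\mu^{-N}e^{-tN+fX}$ and
\[
B(t,f):=\sum_{\g\text{ bridge}}w_{t,f}(\g)\,,\qquad
I(t,f):=\sum_{\g\text{ irreducible}}w_{t,f}(\g)\,.
\]
Thus $B=\sum_{j\ge0}I^j$. By \eqref{eq:HW}, $B(t,0)$ is finite for $t>0$. The Hammersley--Welsh decomposition gives
\begin{equation}\label{eq:HW2}
\frac{e^{-t}}\mu\sum_{N\ge0}c_N\,\mu^{-N}e^{-tN}\,\le\,e^{2B(t,0)},
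\end{equation}
cf. \cite[\S3.1]{MS}, hence $B(t,0)\ge\frac12\log(1/t)-C$ for $t\le1$. Letting $t\to0$ one recovers Kesten's relation $I(0,0)=1$, cf. \cite{Kes}. So $w$ is a probability law on irreducible bridges, which we denote by $\bP$. For $W$ large
\begin{equation}\label{eq:tail}
\bP(D>W)\,\le\,2\,\bE\big[1-e^{-N/W}\big]\,=\,\frac2{B(1/W,0)}\,\le\,\frac C{\log W}\,.
\end{equation}

Let $u_t(r)$ be the sum of $w_{t,0}$ over the bridges of width $r$. Since $u_0(\cdot)$ is the mass function of a renewal process, we have $u_0(r)\le1$. Moreover $u_t(r+r')\ge u_t(r)u_t(r')$. Hence the {\sl mass} $m(t):=-\lim_r r^{-1}\log u_t(r)$ exists, and
\begin{equation}\label{eq:mass}
u_t(r)\le e^{-m(t)r},\qquad\quad t\,\le\, m(t)\,\le\, t+\log\mu\,.
\end{equation}
The last two bounds come from $N\ge X$ and from the straight bridge. H\"older's inequality gives $u_{at}(r)\le u_t(r)^a$ for $0<a<1$, so the function
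\[
k(t)\,:=\,m(t)/t\,\ge\,1\qquad(t>0)
\]
is non--increasing. The next lemma shows that a long walk is unlikely to travel faster than $1/k(t)$.

\begin{lemma}\label{lem:diam}
For $n\ge1$, $r\ge0$ and $t>0$,
\[
w\big(\{\g:\ N=n,\ D\ge r\}\big)\,\le\,\exp\big(C\sqrt n+tn-m(t)\,r\big)\,.
\]
\end{lemma}

\noindent{\bf Proof.}
Choose a coordinate that realizes the diameter. Some part of $\g$ joins the two extreme values of this coordinate without returning to the one from which it starts. Up to a lattice symmetry this part is a bridge of width $D\in[r,n]$. For given length and width, such bridges have weight at most $e^{tn-m(t)r}$ by \eqref{eq:mass}. For given lengths, the parts that precede and follow it have weight at most $e^{C\sqrt n}$ each, by \eqref{eq:HW}. The sum over the symmetry, the width and the lengths has at most $Cn^3$ terms.\qed

\subsection{Zigzags}

Following \cite{DCH}, we call {\sl zigzag} of a bridge a pair of times $p\le q$ such that
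\[
x_i\le x_p\ \ (i\le p)\,,\qquad x_q\le x_i<x_p\ \ (p<i\le q)\,,\qquad x_i>x_q\ \ (i>q)\,.
\]
Its {\sl depth} is $x_p-x_q$, and it {\sl covers} the levels $h$ with $x_q\le h\le x_p$. The zigzags of depth zero are the pairs $(j,j)$ with $j$ a renewal time.

\begin{lemma}\label{lem:zig}
Let $\g$ be a bridge.
\begin{itemize}
\item[(i)] Distinct zigzags occupy disjoint time intervals $[p,q]$. If $\g$ is cut at the times $p,q$ of any family of zigzags, the parts are alternately bridges and images of bridges under the reflection of the first coordinate.
\item[(ii)] Every level $h\in\{0,\dots,X-1\}$ is covered by a zigzag.
\item[(iii)] A zigzag of a piece of $\g$ is a zigzag of $\g$. Every zigzag of $\g$ of positive depth is a zigzag of exactly one piece.
\end{itemize}
\end{lemma}

\noindent{\bf Proof.}
(i) Let $(p,q)$ and $(p',q')$ be zigzags with $p\le p'\le q$. Then $x_{p'}\ge x_p$, which forces $p'=p$. Both $q$ and $q'$ are then the last time at which $\min_{i\ge p}x_i$ is attained, so $q=q'$. The second assertion is immediate from the defining inequalities.

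(ii) Let $j$ be the last time with $x_j\le h$, so that $x_j=h$. Let $p$ be the last time in $[0,j]$ at which $\max_{i\le j}x_i$ is attained, and let $q$ be the last time at which $\min_{i\ge p}x_i$ is attained. Then $x_q\le h\le x_p$. In particular $q\le j$, and $(p,q)$ is a zigzag.

(iii) The first assertion follows from the definitions. For the second, note that by (i) a zigzag of positive depth contains no renewal time.\qed

\medskip
We shall use this lemma through the following {\sl cutting map}. Take a bridge $\g$, a level $h$ and a zigzag $(p,q)$ of depth $r$ that covers $h$. Cutting at $p$ and $q$, and reflecting the middle part, we obtain three bridges $\g^1,\g^2,\g^3$. The second one has width $r$, and
\begin{equation}\label{eq:cut}
w_{t,f}(\g)\,=\,w_{t,f}(\g^1)\;w_{t,-f}(\g^2)\;w_{t,f}(\g^3)\,.
\end{equation}
The pair $(\g,h)$ is determined by these three bridges and by $h-x_q\in\{0,\dots,r\}$. For fixed $r$, the sum of the middle factor over $\g^2$ and over $h-x_q$ is at most $(r+1)e^{-fr}$.

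\subsection{The tilted renewal process}

The identity in the next lemma belongs to Ornstein--Zernike theory, cf. \cite{CC} and \cite[Ch.~4]{MS}. The cutting map gives a short proof.

\begin{lemma}\label{lem:tilt}
For $s>0$ we have $I(s,m(s))=1$, so that $w_{s,m(s)}$ is a probability law $\bP_s$ on irreducible bridges. Moreover
\begin{equation}\label{eq:meanN}
\bE_s[X]<\infty\,,\qquad\quad\bE_s[N]\,\le\, k(s)\,\bE_s[X]\,.
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
Write $m=m(s)$. By definition of the mass, $B(s,f)$ is finite for $f<m$ and infinite for $f>m$. In particular $I(s,m)\le1$, by monotone convergence. Let $B_n(f)$ be the sum of $w_{s,f}$ over the bridges of length at most $n$. For $f>0$ put $Q(f):=\sum_{r\ge0}(r+1)e^{-fr}$. The derivative $B_n'(f)$ is a sum over pairs $(\g,h)$ with $0\le h<X$, so Lemma~\ref{lem:zig}(ii) and the cutting map give
\[
B_n'(f)\,\le\,Q(f)\,B_n(f)^2 .
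\]
Therefore $1/B_n(m)\le 1/B_n(m+a)+a\,Q(m)$ for $a>0$. Letting $n\to\infty$ and then $a\to0$ we get $B(s,m)=\infty$, whence $I(s,m)=1$.

For $0<f<m$ the same inequality yields $\partial_fI=B^{-2}\partial_fB\le Q(f)$, so that $\bE_s[X]\le Q(m)$. Finally, integrate the inequality $sN\le mX+e^{sN-mX}-1$ and use $\bE_s[e^{sN-mX}]=I(0,0)=1$.\qed

\section{Asymptotic behavior of the mass}\label{sec:mass}

In this section we prove the following theorem. Since $c_n\ge\mu^n$, it contains \eqref{eq:intro}.

\begin{theorem}\label{th:sub}
For every $d\ge2$ there is $\eta\in(0,1)$ such that
\begin{equation}\label{eq:k}
m(t)\,\ge\,t\,\big(\log(1/t)\big)^{2\eta}
\end{equation}
for all small $t>0$, and
\begin{equation}\label{eq:sub}
w\big(\{\g:\ N=n,\ D\ge n/(\log n)^\eta\}\big)\,\le\,\exp\big(-n^{2/3}\big)
\end{equation}
for all large $n$.
\end{theorem}

The theorem follows from the fact that $k(\cdot)$ grows by a fixed factor whenever its argument is raised to a fixed power.

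\begin{prop}\label{prop:step}
Let $\gd:=10^{-6}$ and $A:=110\,d$. There is $t_0\in(0,1)$ such that
\[
k(t^A)\,\ge\,(1+\gd)\,k(t)\qquad\quad(0<t\le t_0)\,.
\]
\end{prop}

\noindent{\bf Proof of Theorem~\ref{th:sub}.}
By iteration $k(t_0^{A^j})\ge(1+\gd)^j$. Since $k$ is monotone, \eqref{eq:k} holds as soon as $2\eta<\log(1+\gd)/\log A$. Now apply Lemma~\ref{lem:diam} with $t=n^{-1/3}$ and $r=n/(\log n)^\eta$. For large $n$ we have $m(t)\,r\ge3tn$, and \eqref{eq:sub} follows.\qed

\medskip
The proof of Proposition~\ref{prop:step} follows the two--step plan of \cite{DCH}. A walk that keeps its speed over many scales has many renewal times, and a walk with many renewal times can be bent in too many ways. What is new is that both steps are carried out with losses that are only polynomial in $1/t$.

For the rest of the section $t$ is small, $s:=t^A$, $\kappa:=k(t)$, and we assume for contradiction that
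\begin{equation}\label{eq:hyp}
k(s)\,<\,(1+\gd)\,\kappa\,.
\end{equation}
The symbol $o(1)$ refers to $t\to0$. We set
\[
M:=\bE_s[X]\,\ge\,1\,,\qquad\quad W:=1/m(s)\,.
\]
By \eqref{eq:mass} and \eqref{eq:hyp},
\begin{equation}\label{eq:W}
1\le\kappa\le C/t\,,\qquad m(s)\le C\,t^{A-1},\qquad W\ge c\,t^{1-A}.
\end{equation}

\subsection{Long pieces}

Let $\cL$ be the set of irreducible bridges with $N>t^{-10}$. We first show that under $\bP_s$ these pieces contribute little to the displacement, in any direction.

\begin{lemma}\label{lem:long}
Under \eqref{eq:hyp}, for small $t$,
\[
M\le t^{-5},\qquad\bE_s[N]\le t^{-7},\qquad\bE_s[D\,;\,\cL]\le16\,\gd M\,.
\]
\end{lemma}

\noindent{\bf Proof.}
We call a zigzag {\sl deep} if its depth exceeds $t^{-2}$, and {\sl shallow} otherwise.

\smallskip
{\sl Step 1: deep zigzags are rare.} Let $S(\g)$ be the sum of the depths of the deep zigzags of $\g$. By Lemma~\ref{lem:zig}, $S\le N$ and $S$ is additive over pieces. Cut $\g$ at all its deep zigzags and reflect the parts that go backwards. If there are $j$ deep zigzags, we obtain $2j+1$ bridges which determine $\g$. Their widths add up to $X+2S$, and those in even position have width larger than $t^{-2}$. Take $f:=(1-\gd)m(t)$. By \eqref{eq:mass} we have $u_t(r)e^{fr}\le e^{-\gd tr}$, hence
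\[
\sum_{\g\text{ bridge}}w_{t,f}(\g)\,e^{2fS(\g)}\,\le\,\sum_{j\ge0}\Big(\frac Ct\Big)^{2j+1}e^{-j\gd/t}\,<\,\infty
\]
for small $t$. The left hand side is a geometric series whose ratio is the same sum restricted to irreducible bridges. This ratio is therefore less than one, that is
\[
\bE_s\Big[\exp\Big(f\,(X+2S)-(t-s)N-m(s)X\Big)\Big]\,<\,1\,.
\]
Jensen's inequality and \eqref{eq:meanN} give $f\,(M+2\bE_s[S])\le t\,k(s)\,M$. Since $f=(1-\gd)t\kappa$, assumption \eqref{eq:hyp} yields
\begin{equation}\label{eq:S}
2\,\bE_s[S]\,\le\,3\gd M\,.
\end{equation}

\smallskip
{\sl Step 2: cutting at shallow zigzags.} For an irreducible bridge, call a level $h\in\{0,\dots,X-1\}$ {\sl good} if it is covered by a shallow zigzag, and let $G$ be the number of good levels. A deep zigzag of depth $r$ covers $r+1\le2r$ levels, so Lemma~\ref{lem:zig}(ii) gives
\begin{equation}\label{eq:XGS}
X\,\le\,G+2S\,.
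\end{equation}
We claim that
\begin{equation}\label{eq:G}
\bE_s[G]\,\le\,Ct^{-4},\qquad\quad\bE_s\big[G\,;\,X>t^{-8}\big]\,\le\,Ct^2M\,.
\end{equation}

Fix now $0<f<m(s)$ and write $B=B(s,f)<\infty$. Consider the pairs $(\g,h)$ in which $\g$ is a bridge and $h$ is a good level of one of its pieces. If this piece runs from level $a$ to level $b$ of $\g$, then $a\le h<b$, so $h$ determines the piece. The sum of $w_{s,f}(\g)$ over these pairs equals $B^2\,\bE[G\,e^{-sN+fX}]$. Apply the cutting map at a shallow zigzag $(p,q)$ of the piece that covers $h$. By \eqref{eq:cut} the sum is at most $B^2\sum_{r\le t^{-2}}(r+1)$. Dividing by $B^2$ and letting $f\uparrow m(s)$, we get the first bound in \eqref{eq:G}.

For the second bound we keep only the pairs with $b-a>t^{-8}$. There are two cases.
\begin{itemize}
\item Suppose that $h-a\ge t^{-8}/2$. After time $p$ the walk stays at levels at least $x_q$. So a renewal time of $\g^1$ at a level in $(a,x_q)$ would be a renewal time of $\g$, which is impossible. Hence $\g^1$ is the concatenation of a bridge, an irreducible bridge of width at least $x_q-a\ge t^{-8}/3$, and a bridge of width at most $x_p-x_q\le t^{-2}$.
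\item Suppose that $b-h\ge t^{-8}/2$. Before time $q$ the walk stays at levels at most $x_p$. So $\g^3$ has no renewal time at a level of $\g$ in $(x_p,b)$. Hence $\g^3$ is the concatenation of a bridge of width at most $t^{-2}$, an irreducible bridge of width at least $t^{-8}/3$, and a bridge.
\end{itemize}
Since $u_s(r)e^{fr}\le1$, in each case one of the two factors $B$ in the upper bound can be replaced by $B\,(t^{-2}+1)\,\bP_s(X\ge t^{-8}/3)$. Therefore
\[
\bE_s\big[G\,;\,X>t^{-8}\big]\,\le\,Ct^{-6}\,\bP_s\big(X\ge t^{-8}/3\big)\,\le\,Ct^2M\,,
\]
and \eqref{eq:G} is proven.

From \eqref{eq:S}, \eqref{eq:XGS} and \eqref{eq:G} we get $(1-3\gd)M\le Ct^{-4}$. Thus $M\le t^{-5}$ and $\bE_s[N]\le2\kappa M\le t^{-7}$. We also get
\begin{equation}\label{eq:Xbig}
\bE_s\big[X\,;\,X>t^{-8}\big]\,\le\,(3\gd+o(1))\,M\,.
\end{equation}

\smallskip
{\sl Step 3: from width to length and diameter.} Markov's inequality gives $\bP_s(\cL)\le2\kappa Mt^{10}\le CMt^9$. Together with \eqref{eq:Xbig}, this shows that $\bE_s[X;\cL]\le(3\gd+o(1))M$. Put
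\[
\Xi\,:=\,\big(m(t)-m(s)\big)X-(t-s)N\,.
\]
Then $\bE_s[e^\Xi]=I(t,m(t))=1$, so that $\bE_s[\Xi;\cL^c]\le\bE_s[e^\Xi-1;\cL^c]\le\bP_s(\cL)$. Dividing by $t$ and using \eqref{eq:W}, we obtain
\[
\bE_s[N\,;\,\cL^c]\,\ge\,(\kappa-o(1))\,\bE_s[X\,;\,\cL^c]-CMt^8\,\ge\,(1-3\gd-o(1))\,\kappa M\,.
\]
On the other hand $\bE_s[N]\le(1+\gd)\kappa M$. Hence $\bE_s[N;\cL]\le5\gd\kappa M$.

Finally, Lemma~\ref{lem:diam} shows that for $n>t^{-10}$
\[
\bP_s\big(N=n,\ D\ge3n/\kappa\big)\,\le\,\exp\big(m(s)n+C\sqrt n-2tn\big)\,\le\,e^{-tn}.
\]
Therefore $\bE_s[D;\cL]\le15\gd M+\sum_{n>t^{-10}}ne^{-tn}\le16\gd M$.\qed

\subsection{Arms and corners}

We set
\[
\theta:=1/200\,,\qquad R:=t^{-26},\qquad L:=t^{-35}.
\]
By \eqref{eq:W} we have $R=o(L)$ and $L=o(W)$. An {\sl arm} is a bridge with $W/4\le X\le16W$ such that, for all times $i$ and all $j\ge2$,
\begin{equation}\label{eq:arm}
\big|\g_i^{(j)}\big|\le R+\theta\,x_i\,,\qquad\quad\big|\g_N^{(j)}-\g_i^{(j)}\big|\le R+\theta\,(X-x_i)\,.
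\end{equation}
By Lemma~\ref{lem:long}, a concatenation of about $W/M$ independent pieces of law $\bP_s$ has a good chance of being an arm. This gives the following bound, which is proven in Appendix~\ref{app:cone}.

\begin{lemma}\label{lem:arm}
Under \eqref{eq:hyp}, for small $t$, the set $\cA$ of arms satisfies $w(\cA)\ge c\,W/M$.
\end{lemma}

We have no control on an arm within distance $R$ of its ends, so two perpendicular arms cannot be joined directly. Separating them by a straight segment would cost $\mu^{-CR}$, which is too much. We use instead the following objects. A {\sl corner} is a walk of length $N\le L$ such that
\[
x_i>0\ \ (1\le i\le N)\,,\qquad x_N>2R\,,\qquad\g_i^{(2)}\le\g_N^{(2)}\ \ (0\le i\le N)\,.
\]
Corners are obtained by cutting bridges at a transverse extreme point, a device also used in \cite{DKY}. To put this point where we need it we permute blocks, in the spirit of the cyclic argument of \cite[App.~A]{CGZ}.

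\begin{lemma}\label{lem:corner}
Under \eqref{eq:hyp}, for small $t$, the set $\cC$ of corners satisfies $w(\cC)^2\ge L^{-3}$.
\end{lemma}

\noindent{\bf Proof.}
Let $n:=\lceil2R\rceil$ and $\ell:=2nt^{-7}$, so that $\ell=o(L)$. Concatenate $n$ independent pieces of law $\bP_s$. Let $\pi(y)$ be the probability that the resulting bridge has length at most $\ell$ and ends at a point with second coordinate $y$. By Lemma~\ref{lem:long} and Markov's inequality, $\sum_y\pi(y)\ge1/2$. The function $\pi$ is even and supported in $[-\ell,\ell]$, hence $\sum_y\pi(y)\pi(-y)\ge c/\ell$ by the Cauchy--Schwarz inequality.

Let $\cB$ be the set of bridges with exactly $2n$ pieces, length at most $2\ell$ and $\g_N^{(2)}=0$. On $\cB$ we have $w\ge e^{-2\ell/W}w_{s,m(s)}$, so $w(\cB)\ge c/\ell$.

Now concatenate three elements of $\cB$. Distinct triples give distinct bridges, because the number of pieces is fixed. All three blocks start at second coordinate $0$. By symmetry among the blocks, the triples for which the maximum of the second coordinate is attained in the middle block have weight at least $w(\cB)^3/3$.

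Cut such a bridge at a point of the middle block where the maximum is attained. Each block has width at least $2n>2R$, and $6\ell+1\le L$. So the first part is a corner. The second part becomes a corner once it is run backwards, reflected in the first coordinate and preceded by one step $e_1$. The two corners determine the bridge. Therefore $\mu\,w(\cC)^2\ge c\,\ell^{-3}$, and the claim follows.\qed

\subsection{Proof of Proposition~\ref{prop:step}}

Let $\sigma$ be the exchange of the first two coordinates. Given arms $a_1,a_2,a_3$ and corners $c_1,c_2$, let $\g$ be the concatenation of
\[
a_1\,,\quad c_1\,,\quad\sigma a_2\,,\quad\sigma c_2\,,\quad a_3\,,
\]
and let $P_1,\dots,P_4$ be the four junction points. This path goes in the direction $e_1$, then $e_2$, then $e_1$ again. We show that it is a bridge from which the five parts can almost be recovered.

\smallskip
{\sl The path is self--avoiding.} The arm $a_1$ lies in $\{y^{(1)}\le P_1^{(1)}\}$, while $c_1$ lies in the complement after its first point. In the same way $c_1$ lies in $\{y^{(2)}\le P_2^{(2)}\}$, while $\sigma a_2$ lies in the complement after its first point. To compare $a_1$ with $\sigma a_2$, move the origin to $P_1$, so that $P_2^{(1)}>2R$ and $P_2^{(2)}\ge0$. A common point $y$ would satisfy $y^{(1)}\le0$ and, by \eqref{eq:arm},
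\[
y^{(2)}\le R+\theta\,|y^{(1)}|\,,\qquad\quad P_2^{(1)}+|y^{(1)}|\le R+\theta\,y^{(2)}.
\]
These inequalities imply $P_2^{(1)}\le2R$, a contradiction. So the first three parts form a self--avoiding path. Applying $\sigma$, we see that the last three parts do as well.

It remains to separate the first two parts from the last two. We have
\begin{equation}\label{eq:sep}
\begin{aligned}
y^{(2)}&\le P_2^{(2)}+R+16\theta W&&\text{ on $a_1$ and $c_1$},\\
y^{(2)}&\ge P_3^{(2)}-R-16\theta W&&\text{ on $\sigma c_2$ and $a_3$}.
\end{aligned}
\end{equation}
These two regions are disjoint, because $P_3^{(2)}-P_2^{(2)}\ge W/4>2R+32\theta W$.

\smallskip
{\sl The path is a bridge.} On the three middle parts the level differs from $P_1^{(1)}$ by at most $2L+R+16\theta W<W/10$. The arms $a_1$ and $a_3$ are bridges with widths between $W/4$ and $16W$. So $\g$ is a bridge of width at most $33W$.

\smallskip
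{\sl Each bridge is obtained at most $(CL)^{4d}$ times.} Suppose that two choices of the five parts give the same $\g$, with first junction points $P_1$ and $P_1'$. We may assume that $P_1'$ is not visited before $P_1$. Put $\Delta:=P_1'-P_1$. The point $P_1$ lies on an arm that ends at $P_1'$, so
\[
|\Delta^{(j)}|\,\le\,R+\theta\,|\Delta^{(1)}|\,\le\,R+16\theta W\qquad(j\ge2)\,.
\]
Since $P_1^{(2)}\le P_2^{(2)}$, the point $P_1'$ belongs to the first region in \eqref{eq:sep}. So it lies on $c_1$ or on $\sigma a_2$, and in both cases
\[
|\Delta^{(1)}|\,\le\,L+R+\theta\,|\Delta^{(2)}|\,.
\]
It follows that $|\Delta|_\infty\le3L$. The same argument applies from the other end of the path, using $P_4^{(2)}\ge P_3^{(2)}$. It shows that two possible positions of $P_4$ are within distance $3L$. Moreover $P_2$ is within distance $L$ of $P_1$, and $P_3$ is within distance $L$ of $P_4$. Since $\g$ is self--avoiding, the four junction points determine the five parts, and the claim follows.

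\smallskip
{\sl Conclusion.} Since $u_0(r)\le1$, the bridges of width at most $33W$ have weight at most $33W+1$. Therefore
\[
w(\cA)^3\,w(\cC)^2\,\le\,(CL)^{4d}\,(33W+1)\,.
\]
By Lemmas~\ref{lem:long}, \ref{lem:arm} and \ref{lem:corner} this gives $W^2\le CM^3L^{4d+3}\le Ct^{-120-140d}$. Since $A-1>60+70d$, this contradicts \eqref{eq:W} when $t$ is small. So \eqref{eq:hyp} fails for all small $t$.\qed

\section{The localized regime}\label{sec:loc}

We now return to the pinning model. From here on $\eta$ is the exponent of Theorem~\ref{th:sub}.

\begin{theorem}\label{th:main}
Let $d\ge2$. If $V$ is finitely supported and $\sum_yV(y)>0$, then $\tf(V)>0$. In particular $\beta_c=0$. Moreover, for all small $\beta>0$,
\begin{equation}\label{eq:lower}
\tf(\beta)\,\ge\,\exp\big(-\exp(\beta^{-C})\big)\,.
\end{equation}
\end{theorem}

In this section $W$ denotes a positive integer. Let $b_n(W)$ be the number of bridges of length $n$ that stay in the slab $\{|y^{(d)}|\le W\}$ and end in the hyperplane $\{y^{(d)}=0\}$. This sequence is positive and supermultiplicative, so $\mu_W:=\lim_nb_n(W)^{1/n}$ exists. The theorem is a consequence of the following bound on the cost of confinement.

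\begin{prop}\label{prop:slab}
For every large integer $W_0$ there is an integer $W\in[W_0,\exp(W_0^2)]$ such that
\begin{equation}\label{eq:slab}
\log\mu-\log\mu_{3W}\,\le\,\frac1{W(\log W)^{\eta/2}}\,.
\end{equation}
\end{prop}

We first reduce \eqref{eq:slab} to a property of a single piece. For an irreducible bridge put $Y:=\g_N^{(d)}$. Then $|Y|\le D$, and under $\bP$ the law of $Y$ given $(N,D)$ is symmetric.

\begin{lemma}\label{lem:cos}
If $\log\mu-\log\mu_{3W}>\tau>0$, then
\begin{equation}\label{eq:crit}
\frac12\,\bE\big[e^{\tau N}-1\,;\,D\le W\big]\,\le\,\bP(D>W)+\bE\Big[\frac{D^2}{W^2}\,;\,D\le W\Big].
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
We claim that
\[
\lambda\,:=\,\bE\Big[e^{\tau N}\cos\Big(\frac{\pi Y}{4W}\Big)\,;\,D\le W\Big]\,<\,1\,.
\]
This implies \eqref{eq:crit}, because on $\{D\le W\}$ the cosine is at least $\max(1/2,\,1-D^2/W^2)$.

Suppose that $\lambda\ge1$, and set $\psi(y):=\cos(\pi y/4W)\,\ind_{\{|y|<2W\}}$. We have $\psi(y)\ge\cos(\pi y/4W)$ for $|y|\le3W$. By the symmetry of $Y$, for $|y|<2W$,
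\[
\bE\big[e^{\tau N}\psi(y+Y)\,;\,D\le W\big]\,\ge\,\lambda\,\psi(y)\,\ge\,\psi(y)\,.
\]
Consider the bridges with $j$ pieces, all of diameter at most $W$, that satisfy $|y^{(d)}|<2W$ at every renewal time. Iterating the last inequality from $y=0$, we see that the sum of $\mu^{-N}e^{\tau N}$ over these bridges is at least $1$, for every $j$. They stay in the slab $\{|y^{(d)}|\le3W\}$. We bring them back to the hyperplane by adding one step $e_1$ and fewer than $2W$ steps $\pm e_d$. This operation is injective and produces bridges. Hence $\sum_nb_n(3W)\,\mu^{-n}e^{\tau n}=\infty$, so $\mu_{3W}\ge\mu e^{-\tau}$, against the assumption.\qed

\medskip
\noindent{\bf Proof of Proposition~\ref{prop:slab}.}
Put $T(W):=\bP(D>W)$. Suppose that \eqref{eq:slab} fails for some large $W$, so that \eqref{eq:crit} holds with $\tau:=W^{-1}(\log W)^{-\eta/2}$. We show that $T$ is then almost constant between $W/2$ and $W$.

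Call an irreducible bridge {\sl fast} if $D\ge\sqrt W$ and $N\le D(\log D)^\eta$. A fast bridge satisfies $N\ge\sqrt W$ and $D\ge N/(\log N)^\eta$. By \eqref{eq:sub} the fast bridges have probability at most $W^{-2}$.

If a bridge with $D\le W$ is not fast, then $D^2/W^2\le\tau N/4$. Indeed for $D<\sqrt W$ we have $D^2/W^2\le NW^{-3/2}$, and otherwise $D^2/W^2\le D/W\le NW^{-1}(\frac12\log W)^{-\eta}$. Therefore \eqref{eq:crit} gives
\[
\frac14\,\bE\big[e^{\tau N}-1\,;\,D\le W\big]\,\le\,T(W)+W^{-2}.
\]
The bridge made of a single step contributes at least $\tau/\mu$ to this expectation. A bridge with $W/2<D\le W$ that is not fast has $\tau N\ge\frac14(\log W)^{\eta/2}$, hence $e^{\tau N}-1\ge4(\log W)^2$. So
\[
\frac\tau{4\mu}+(\log W)^2\,\big(T(W/2)-T(W)-W^{-2}\big)\,\le\,T(W)+W^{-2}.
\]
The terms containing $W^{-2}$ are $o(\tau)$. We conclude that
\begin{equation}\label{eq:flat}
T(W)\,\ge\,\frac c{W\log W}\qquad\text{and}\qquad T(W)\,\ge\,\frac{T(W/2)}{1+(\log W)^{-2}}\,.
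\end{equation}

Suppose now that \eqref{eq:slab} fails for all $W=2^jW_0$ with $0\le j\le J$, where $J$ is the largest integer such that $2^JW_0\le\exp(W_0^2)$. The sum over $j$ of $(\log(2^jW_0))^{-2}$ is bounded, so \eqref{eq:flat} gives
\[
T(2^JW_0)\,\ge\,c\,T(W_0)\,\ge\,\frac c{W_0\log W_0}\,.
\]
But \eqref{eq:tail} gives $T(2^JW_0)\le C/W_0^2$. This is a contradiction for large $W_0$.\qed

\medskip
\noindent{\bf Proof of Theorem~\ref{th:main}.}
We average over the position of the hyperplane, as in \cite{Mad}. Let $V$ be supported in $[-v,v]$, with $v$ an integer, and put $\overline V:=\sum_yV(y)$ and $J:=3W+v$. For a bridge $\g$ counted by $b_n(3W)$ we have
\[
\sum_{y=-J}^J\ \sum_{i=1}^nV\big(y+\g_i^{(d)}\big)\,=\,n\,\overline V\,.
\]
So the inner sum is at least $n\overline V/(2J+1)$ for some $y=y(\g)$. Form the walk that goes straight from $0$ to $y\,e_d$, then follows $\g$, and then makes $J-|y|$ steps $e_1$. It is self--avoiding, it has length $n+J$, and it determines $\g$. Hence
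\[
Z_{V,n+J}\,\ge\,b_n(3W)\,\exp\Big(\frac{n\,\overline V}{2J+1}-J\,\|V\|_\infty\Big).
\]
If $W$ satisfies \eqref{eq:slab}, it follows that
\begin{equation}\label{eq:final}
\tf(V)\,\ge\,\frac{\overline V}{6W+2v+1}\,-\,\frac1{W(\log W)^{\eta/2}}\,.
\end{equation}
By Proposition~\ref{prop:slab} there are arbitrarily large such $W$, so $\tf(V)>0$.

For $V=\beta\ind_{\{0\}}$ take $W_0:=\lceil\exp((14/\beta)^{2/\eta})\rceil$. Then \eqref{eq:final} gives $\tf(\beta)\ge\beta/(14W)$ for some $W\le\exp(W_0^2)$, which implies \eqref{eq:lower}.\qed

\subsection{More on the transition}

In the plane the contacts of a walk lie on a line, so there are at most $D+1$ of them. Lemma~\ref{lem:diam} then shows that $\tf(\beta)\le t$ whenever $m(t)\ge\beta$. By \eqref{eq:k}, for $d=2$ and small $\beta$,
\[
0\,<\,\tf(\beta)\,\le\,\frac\beta{(\log(1/\beta))^{2\eta}}\,,
\]
so the transition at $\beta=0$ is continuous.

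\begin{rem}\rm
One may reward the {\sl edges} of the walk that lie in the hyperplane, instead of the vertices. The critical point is again zero. Indeed, between two consecutive steps orthogonal to $e_d$ a walk goes straight. So for $\varepsilon>0$ small enough and $n$ large, at most $(3/2)^n$ walks of length $n$ have fewer than $\varepsilon n$ such steps. If $W$ is large and satisfies \eqref{eq:slab}, then $\mu_{3W}>3/2$, and at least half of the bridges counted by $b_n(3W)$ have $\varepsilon n$ such steps or more. The proof above then gives \eqref{eq:final} with $v=0$ and with $\varepsilon\beta$ in place of $\overline V$.
\end{rem}

\begin{rem}\rm
Our quantitative bounds are far from the predicted ones. If the typical diameter is $N^\nu$, scaling theory suggests that confinement costs $W^{-1/\nu}$ per step \cite{DdG}, and hence that $\tf(\beta)$ is of order $\beta^{1/(1-\nu)}$. We do not prove any power law. We also leave open the order of the transition for $d\ge3$, and in the presence of a hard wall.
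\end{rem}

\appendix

\section{A cone estimate}\label{app:cone}

We prove Lemma~\ref{lem:arm}, with the notation of Section~\ref{sec:mass}. In particular $W=1/m(s)$.

Fix an integer $n\in[W/M,2W/M]$ and concatenate $n$ independent pieces of law $\bP_s$. Let $X_i$, $D_i$ and $Y_i^{(j)}$ be the width, the diameter and the $j$--th coordinate of the displacement of the $i$--th piece. Let $\chi_i$ be the indicator that this piece belongs to $\cL$. With $\rho:=t^{-25}$, consider the event that for all $l\le n$ and all $j\ge2$
\begin{gather}
\sum_{i\le l}X_i\,(1-\chi_i)\,\ge\,\frac{Ml}2-\rho\,,\qquad\quad
\Big|\sum_{i\le l}Y_i^{(j)}(1-\chi_i)\Big|\,\le\,\frac{\theta Ml}4+\rho\,,\label{eq:A1}\\
\sum_{i\le l}D_i\,\chi_i\,\le\,\frac{\theta Ml}4\,.\label{eq:A2}
\end{gather}

The summands in \eqref{eq:A1} are bounded by $t^{-10}$. Those of the first sum have mean at least $(1-16\gd)M$, by Lemma~\ref{lem:long}. Those of the second sum are centered, by symmetry. Since $M\ge1$, a violation of \eqref{eq:A1} requires a deviation from the mean of at least $\rho+cl$. By Hoeffding's inequality its probability is at most
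\[
C\sum_{l\ge1}\exp\Big(-\frac{(\rho+cl)^2\,t^{20}}{2l}\Big)\,\le\,C\,t^{-20}\exp\big(-c\,t^{-5}\big)\,=\,o(1)\,.
\]
For non--negative IID variables $\xi_i$ and $a>0$, the maximal ergodic inequality states that $\sup_l l^{-1}\sum_{i\le l}\xi_i$ exceeds $a$ with probability at most $\bE[\xi_1]/a$. By Lemma~\ref{lem:long}, \eqref{eq:A2} therefore fails with probability at most $64\gd/\theta<1/10$.

Suppose that \eqref{eq:A1} and \eqref{eq:A2} hold. A point $y$ of the $(l+1)$--th piece then satisfies $y^{(1)}\ge Ml/2-\rho$ and, for $j\ge2$,
\[
|y^{(j)}|\,\le\,\frac{\theta Ml}4+\rho+\frac{\theta M(l+1)}4+t^{-10}\,\le\,\theta\,y^{(1)}+4\rho\,\le\,\theta\,y^{(1)}+R\,.
\]
This is the first condition in \eqref{eq:arm}. The second one follows from the same event for the pieces taken in reverse order. On these events the total width is at least $Mn/2-\rho\ge W/4$. By Markov's inequality it exceeds $16W$ with probability at most $1/8$. So the concatenation is an arm with probability at least $1/2$, for small $t$.

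On arms we have $w\ge e^{-m(s)X}\,w_{s,m(s)}\ge e^{-16}\,w_{s,m(s)}$. Hence the arms with exactly $n$ pieces have weight at least $e^{-16}/2$. There are at least $W/(2M)$ admissible values of $n$, and the lemma follows.\qed

\end{document}
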